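\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\cm}{\mathcal M}
\newcommand{\cz}{\mathcal Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cl}{\mathcal L}
\newcommand{\cg}{\mathcal G}
\newcommand{\x}{\mathbf x}
\newcommand{\vv}{\mathbf v}
\newcommand{\w}{\mathbf w}
\newcommand{\vre}{\varepsilon}
\newcommand{\E}{\tilde E(\cm,\cz,\cR)}
\newcommand{\nt}[1]{\|#1\|_{\T}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Schmidt's game, fractals, and the limits of lacunarity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For matrices $M_k$, uniformly discrete sets $Z_k$ and radii $r_k$, consider the set of $\x$ with $\inf_k d(M_k\x,Z_k)/r_k>0$. Broderick, Fishman and Kleinbock showed that it is winning on suitable fractals when $(M_k)$ is lacunary and $r_k=1$. We replace lacunarity by a necessary and sufficient condition. We also give a dimension bound on fractals, under a condition which on the line is necessary even for nonemptiness. For integer targets we improve the Peres--Schlag bound in Erd\H os's problem on lacunary sequences: if $t_{k+1}/t_k\ge1+\vre$, then for some $x$ every $t_kx$ is at distance at least $c\vre/\sqrt{\log(1/\vre)}$ from $\Z$. In contrast, under the weaker assumption $t_{k+N}>2t_k$ their bound $c/(N\log N)$ is shown to be optimal.
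\end{abstract}
\maketitle

\section{Introduction}

Let $\cm=(M_k)$ be a sequence of nonzero real $m\times n$ matrices whose operator norms $t_k=\|M_k\|_{op}$ tend to infinity. It is called {\sl lacunary\/} if $\inf_k t_{k+1}/t_k>1$. A sequence $\cz=(Z_k)$ of subsets of $\R^m$ is {\sl $\delta$-uniformly discrete\/} if distinct points of any one $Z_k$ are more than $\delta$ apart, and {\sl uniformly discrete\/} if this holds for some $\delta>0$. Given a sequence $\cR=(r_k)$ in $(0,1]$, put
\begin{equation}
\E=\Big\{\x\in\R^n:\ \inf_{k\in\N}\frac{d(M_k\x,Z_k)}{r_k}>0\Big\}.
\end{equation}
For $M_k=M^k$, $Z_k=\mathbf y+\Z^n$ and $r_k=1$, these are the points whose orbits modulo $\Z^n$ stay away from $\mathbf y$. Broderick, Fishman and Kleinbock proved the following; see \S\S\ref{games}--\ref{measures} for the terminology.

\begin{thm}\label{old}\cite[Theorem 1.3]{BFK}
If $K\subset\R^n$ is the support of an absolutely decaying measure, there is $\alpha(K)>0$ such that $\E$ is $\alpha(K)$-winning on $K$ whenever $\cm$ is lacunary, $\cz$ is uniformly discrete and $r_k\equiv1$.
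\end{thm}

Under the same hypotheses, Broderick, Fishman and Simmons \cite[Theorem 4.1]{BFS} showed that the set is hyperplane absolute winning (HAW). Outside the lacunary case, Moshchevitin \cite{M1} obtained the winning property for $m=n=1$, $Z_k=\Z$ and $r_k=k^{-a}$, $a>0$, when $t_{k+1}/t_k\ge1+k^{-o(1)}$. Our first theorem contains these results and finds the exact range in which the conclusion of Theorem \ref{old} holds.

\begin{thm}\label{win}
The following conditions on $\cm$ and $\cR$ are equivalent.
\begin{itemize}
\item[(a)] For every $s>0$ one has $\displaystyle W_s:=\sup_{T>0}\sum_{k:\,T\le t_k<2T}r_k^s<\infty$.
\item[(b)] $\E$ is HAW for every uniformly discrete $\cz$.
\item[(c)] $\E$ is $\alpha(K)$-winning on $K$ for every uniformly discrete $\cz$ and every $K$ as in Theorem \ref{old}.
\item[(d)] $\E$ is winning on $\R^n$ for every uniformly discrete $\cz$.
\end{itemize}
\end{thm}

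For example, when $t_k=e^{\sqrt k}$, condition (a) holds if $r_k$ decays faster than every power of $k$, and fails if $r_k=k^{-a}$. By \cite[Theorem 1.1]{HLWY}, condition (b) also gives full dimension on every irreducible self-conformal set.

When (a) fails, the set may still be large. Put
\[
\Sigma_\gamma=\sup_{\rho>0}\ \sum_{k:\ r_k\le\rho t_k\le2}r_k^\gamma .
\]

\begin{thm}\label{dim}
Suppose that $(t_k)$ is nondecreasing and $(r_k)$ is nonincreasing.
\begin{itemize}
\item[(i)] Let $K$ be the support of a $(C,\gamma)$-absolutely decaying Federer measure $\mu$, and let $\Sigma_\gamma<\infty$. Then for every uniformly discrete $\cz$ and every open $U$ meeting $K$,
\[
\dim\big(\E\cap K\cap U\big)\ge\underline d_\mu(U).
\]
\item[(ii)] If $n=1$ and $\Sigma_1=\infty$, then $\E=\varnothing$ for some uniformly discrete $\cz$.
\end{itemize}
\end{thm}

Here $\underline d_\mu(U)$ is the infimum over $K\cap U$ of the lower pointwise dimension of $\mu$. Lebesgue measure has $\gamma=1$, so on the line the theorem is a dichotomy. Part (i) carries to fractals the method of Peres and Schlag \cite{PS}, which was developed for Lebesgue measure in \cite{M2,M3,BM,R}.

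\smallskip
Part (ii) says that this method cannot be improved for general targets. We next show that it can be improved for translates of $\Z$. Write $\nt u=d(u,\Z)$, and let $\log$ denote the logarithm to base $2$. Erd\H os asked whether, for integers with $t_{k+1}/t_k\ge1+\vre$, there is $x$ for which $(t_kx)$ is not dense modulo $1$. After work of de Mathan, Pollington, Katznelson, and Akhunzhanov and Moshchevitin (see \cite{PS} for the history), Peres and Schlag \cite[Theorem 1.1]{PS} found $x$ with
\begin{equation}\label{PSbound}
\inf_k\nt{t_kx}\ge\frac{c\,\vre}{\log(1/\vre)} .
\end{equation}
By Dirichlet's theorem, nothing better than $c\vre$ is possible. To our knowledge, \eqref{PSbound} has remained the best bound. We halve the exponent of the logarithm, for real $1\times n$ matrices and arbitrary shifts.

\begin{thm}\label{sqrt}
For every $n$ there is $c>0$ with the following property. Let $0<\vre\le1/2$, let $\vv_k\in\R^n\smallsetminus\{0\}$ satisfy $\|\vv_{k+1}\|\ge(1+\vre)\|\vv_k\|$, and let $y_k\in\R$. Then the set of $\x\in\R^n$ such that
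\[
\inf_{k\in\N}\nt{\vv_k\cdot\x-y_k}\ge\frac{c\,\vre}{\sqrt{\log(1/\vre)}}
\]
is nonempty, and has Hausdorff dimension at least $n-1/\sqrt{\log(1/\vre)}$.
\end{thm}

\begin{cor}\label{chrom}
Let $0<\vre\le1/2$, and let $t_k\in\N$ satisfy $t_{k+1}/t_k\ge1+\vre$. Then the graph on $\Z$ in which two integers are adjacent when they differ by some $t_k$ has chromatic number $O\big(\vre^{-1}\sqrt{\log(1/\vre)}\big)$.
\end{cor}

The bound in \cite{PS} is $O(\vre^{-1}\log(1/\vre))$. Peres and Schlag deduce \eqref{PSbound} from a more general statement \cite[Theorem 3.1]{PS}: if $t_{k+N}>2t_k$ for all $k$, then $\inf_k\nt{t_kx}\ge c/(N\log N)$ for some $x$. That statement turns out to be optimal, so lacunary sequences behave differently from unions of lacunary sequences of the same density.

\begin{thm}\label{sharp}
For every integer $N\ge4$ there is an increasing sequence of positive integers with $t_{k+N}>2t_k$ for all $k$, such that
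\[
\inf_k\nt{t_kx}\le\frac{12}{N\log N}\qquad\text{for every }x\in\R.
\]
\end{thm}

The proof of Theorem \ref{sqrt} also applies to sequences of polynomial growth. Answering a question of Schmidt, Moshchevitin \cite{M3} found $x$ with $\liminf_k k\log k\,\nt{k^2x}>0$. We obtain

\begin{thm}\label{poly}
Let $(t_k)$ be an increasing sequence of positive integers with $t_k\asymp k^d$ for some $d\ge1$, and let $y_k\in\R$. Then the set of $x\in\R$ with
$\liminf_{k}k\sqrt{\log k}\,\nt{t_kx-y_k}>0$
has Hausdorff dimension $1$.
\end{thm}

The tools are collected in \S\S\ref{games}--\ref{gcd}, and the theorems are proved in \S\ref{proofs}. We do not decide whether the square root in Theorem \ref{sqrt} can be removed; see \S\ref{remarks}.

\section{Schmidt's game}\label{games}

We write $B(\x,\rho)$ for a closed Euclidean ball, and $\cl^{(\rho)}$ for the closed $\rho$-neighborhood of an affine hyperplane $\cl$.

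Let $K\subset\R^n$ be closed and $0<\alpha,\beta<1$. In Schmidt's game \cite{S} on $K$, Bob and Alice alternately choose nested balls centered in $K$, with Bob moving first. Each move of Alice multiplies the radius by $\alpha$, and each later move of Bob multiplies it by $\beta$. A set $S$ is {\sl $\alpha$-winning on $K$\/} if for every $\beta$ Alice can force the common point of the balls into $S$. It is {\sl winning on $K$\/} if this holds for some $\alpha$.

In the {\sl hyperplane absolute game\/} \cite{BFKRW} with parameter $\beta<1/3$, Bob chooses balls $B_0\supset B_1\supset\cdots$ in $\R^n$ with radii $\rho_{i+1}\ge\beta\rho_i$. After seeing $B_i$, Alice names a set $\cl^{(\rho)}$ with $\rho\le\beta\rho_i$, which $B_{i+1}$ must avoid. A set $S$ is HAW if for every $\beta$ she can force $\bigcap B_i$ to meet $S$.

In the {\sl potential game\/} with parameters $0<\beta<1$ and $s>0$, Alice instead names countably many sets $\cl_k^{(\sigma_k)}$ with $\sum_k\sigma_k^s\le(\beta\rho_i)^s$, and Bob need not avoid them. She wins if $\rho_i\not\to0$, or if the limit point lies in $S$ or in one of the sets she has named.

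\begin{prop}\label{potential}\cite[Theorem C.8]{FSU}
$S$ is HAW if and only if Alice can win the potential game for all $\beta$ and $s$.
\end{prop}

Hyperplanes enter through an observation from \cite[\S4]{BFK}.

\begin{lem}\label{slab}
Let $\cz$ be $\delta$-uniformly discrete, let $B$ be a ball of radius at most $\delta/(4t_k)$, and let $0<u\le\delta/4$. Then $\{\x\in B:d(M_k\x,Z_k)\le u\}\subset\cl^{(u/t_k)}$ for some hyperplane $\cl$.
\end{lem}

\begin{proof}
Since $M_kB$ has diameter at most $\delta/2$, at most one $\mathbf z\in Z_k$ is within $u$ of it. Take a unit vector $\w$ with $\|M_k^T\w\|=t_k$, and let $\cl=\{\x:M_k^T\w\cdot\x=\w\cdot\mathbf z\}$.
\end{proof}

For the converse part of Theorem \ref{win}, Bob will confine the game to a thin set. For integers $p\ge1$ and $b\ge2$ let
\[
F_{p,b}=\Big\{\sum_{i\ge1}b^{-i}\mathbf d_i:\ \mathbf d_i\in\{-p,\dots,p\}^n\Big\}.
\]

\begin{lem}\label{bob}
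If $p\ge\sqrt n/\alpha$, $b\ge2p$ and $g\in O(n)$, then every set which is $\alpha$-winning on $\R^n$ meets $gF_{p,b}$.
\end{lem}

\begin{proof}
We may assume that $g$ is the identity. Take $\beta=1/(\alpha b)$. Bob plays the balls $B(\x_j,pb^{-j-1})$, $j\ge0$, where $\x_j=\sum_{i\le j}b^{-i}\mathbf d_i$. He chooses $\mathbf d_{j+1}$ by rounding, so that $\x_{j+1}$ is within $\frac12\sqrt n\,b^{-j-1}$ of the center of Alice's ball. This is legal because $\frac12\sqrt n+p/b\le\alpha p$.
\end{proof}

\section{Absolutely decaying measures and the local lemma}\label{measures}

Let $\mu$ be a locally finite Borel measure on $\R^n$ with support $K$. It is {\sl $(C,\gamma)$-absolutely decaying\/} if
\begin{equation}\label{decay}
\mu\big(B(\x,\rho)\cap\cl^{(\sigma)}\big)<C(\sigma/\rho)^\gamma\mu\big(B(\x,\rho)\big)
\end{equation}
for all $\x\in K$, all hyperplanes $\cl$, all $\sigma>0$ and all $\rho$ below a fixed threshold. In this case any $\alpha<1/(2C^{1/\gamma}+1)$ serves as $\alpha(K)$ in Theorem \ref{old}, and we use the same values. The measure is {\sl Federer\/} if $\mu(B(\x,2\rho))\ll\mu(B(\x,\rho))$ for such $\x$ and $\rho$. Its {\sl lower pointwise dimension\/} is $\underline d_\mu(\x)=\liminf_{\rho\to0}\log\mu(B(\x,\rho))/\log\rho$.

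We need a version of the one-sided local lemma \cite[Lemma 2.1]{PS} which also gives a dimension bound. Let $Q_0\subset K$ be a Borel set, and normalize $\mu$ so that $\mu(Q_0)=1$. Fix successively finer finite Borel partitions of $Q_0$, indexed by $i\ge0$ and starting from $\{Q_0\}$. Call their members {\sl cells of level $i$}, and assume that these have diameter $O(2^{-i})$.

An {\sl obstacle\/} is a Borel set $E\subset Q_0$ equipped with integers $0\le i^-(E)<i^+(E)$ and a number $\theta(E)\ge0$. We consider families in which, for each $i$, finitely many obstacles have $i^+=i$, and their union is a union of cells of level $i$. Let $G_i$ be what remains of $Q_0$ after all obstacles with $i^+\le i$ are removed.

\begin{lem}\label{local}
Let $\eta_i\in(0,1]$ satisfy $\inf_{i\ge1} i^2\eta_i>0$. Suppose that for each obstacle $E$,
\begin{equation}\label{density}
\mu(E\cap Q)\le\theta(E)\mu(Q)
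\end{equation}
for every cell $Q$ of level $i^-(E)$ which meets $G_{i^+(E)-1}$. Suppose also that for each $i\ge1$,
\begin{equation}\label{cost}
\sum_{E:\ i^+(E)=i}\theta(E)\,2^{\eta_{i^-(E)+1}+\dots+\eta_i}\le\frac{\eta_i}4 .
\end{equation}
Then $G=\bigcap_i\overline{G_i}$ is nonempty, and $\dim G\ge\inf_{\x\in G}\underline d_\mu(\x)-\limsup_i\eta_i$.
\end{lem}

\begin{proof}
For $i\ge1$ let $C_i$ be any union of cells of level $i$ with
\begin{equation}\label{extra}
\mu(C_i)\le\tfrac14\eta_i2^{-\eta_1-\dots-\eta_i},
\end{equation}
and put $G_i'=G_i\smallsetminus(C_1\cup\dots\cup C_i)$. We claim that $\mu(G_i')\ge2^{-\eta_i}\mu(G'_{i-1})$.

Assume this for smaller indices. Then $\mu(C_i)\le\frac14\eta_i\mu(G'_{i-1})$. Let $E$ have $i^+=i$ and $i^-=a$. A cell of level $a$ which meets $G'_{i-1}$ is contained in $G'_a$ and satisfies \eqref{density}. Hence
\[
\mu(E\cap G'_{i-1})\le\theta(E)\mu(G'_a)\le\theta(E)2^{\eta_{a+1}+\dots+\eta_{i-1}}\mu(G'_{i-1}).
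\]
By \eqref{cost}, step $i$ removes a proportion at most $\eta_i/2$ of $G'_{i-1}$. As $1-\eta_i/2\ge2^{-\eta_i}$, the claim follows. By compactness, the subset $\bigcap\overline{G_i'}$ of $G$ is nonempty.

Now let $\sigma<\inf_G\underline d_\mu$ and $\eta>\limsup\eta_i$, and suppose that $\dim G<\sigma-\eta$. The set $G$ is the union over $l\in\N$ of
\[
G^l=\{\x\in G:\mu(B(\x,\rho))\le l\rho^\sigma\text{ for all }\rho\le1\}.
\]
Given $\omega>0$, cover each $G^l$ by small open balls centered in it, whose radii satisfy $\sum l\rho^{\sigma-\eta}\le2^{-l}\omega$. Let $C_i$ be the union of the cells of level $i$ which meet one of these balls with radius in $(2^{-i-1},2^{-i}]$. Then $\mu(C_i)\ll\omega2^{-\eta i}$, so \eqref{extra} holds if $\omega$ is small. A point of $\bigcap\overline{G_i'}$ then lies in $G$ but in none of the balls, a contradiction.
\end{proof}

The next lemma shows how far this approach can go for general targets.

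\begin{lem}\label{cover}
Let $\rho>0$ and $0<\lambda\le1$. Let $I$ be a finite set of indices with $r_k\le\rho t_k\le2$ for $k\in I$ and $\lambda\sum_{k\in I}r_k\ge16$. Then there are two-sided arithmetic progressions $X_k\subset\R$, with steps in $[2/t_k,4/t_k)$, such that every $x\in\R$ satisfies $d(x,X_k)\le\lambda r_k/t_k$ for some $k\in I$.
\end{lem}

\begin{proof}
Put $\ell_k=\lambda r_k/t_k\le\rho$, and define integers $a_k\ge0$ by $2\le2^{a_k}\rho t_k<4$. For each $a$, divide the indices with $a_k=a$ into $n_a$ batches with $\rho\le\sum\ell_k<2\rho$ and a remainder with $\sum\ell_k<\rho$. Then
\[
\sum_{a\ge0}(2n_a+1)2^{-a}\ge\sum_{k\in I}\frac{\ell_k}{2^{a_k}\rho}\ge4,
\]
so $\sum n_a2^{-a}\ge1$. Treat the batches in order of increasing $a$, and assign to each a residue class modulo $2^a$ disjoint from the earlier ones, for as long as this is possible. The assigned classes cover $\Z$. For a batch with class $j+2^a\Z$, lay intervals of lengths $\ell_k$ end to end so as to cover $[j\rho,(j+1)\rho]$, and repeat them with period $2^a\rho$. Their midpoints form the progressions $X_k$. The other $X_k$ are arbitrary.
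\end{proof}

\section{GCD sums}\label{gcd}

In this section implied constants depend only on $n$. Let $N=2^L$ with $L\in\N$, and put $h=\lceil\sqrt L\,\rceil$. The use of GCD sums to bound variances goes back to Koksma and G\'al; see \cite{ABS}. We need the following weak form of a theorem of Bondarenko and Seip \cite[Theorem 1]{BS}. There is an absolute constant $C_0\in\N$ such that for distinct positive integers $q_1,\dots,q_R$ with $R\le N$,
\begin{equation}\label{BS}
\sum_{k,l=1}^R\frac{\gcd(q_k,q_l)}{\sqrt{q_kq_l}}\le\Gamma R,\qquad\text{where }\Gamma=2^{C_0h}.
\end{equation}

Let $S$ be a set of at most $N$ indices such that $t_k=\|\vv_k\|\in[T,2T)$ for $k\in S$, and let $H\le N$ be a positive integer. Put $\mathrm e(u)=e^{2\pi iu}$, $\phi_k(\x)=\vv_k\cdot\x-y_k$ and
\begin{equation}\label{deff}
f(\x)=\sum_{k\in S}\sum_{a=1}^H\Big(1-\frac aH\Big)\mathrm e\big(a\phi_k(\x)\big).
\end{equation}
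All cubes are axis-parallel. Call a cube of side $2^{-n-3}/(HT)$ {\sl crowded\/} if $|f|>N$ at all of its points.

\begin{lem}\label{fejer}
Let $Q$ be a cube of side $2^{-n-3}/(HT)$ which is not crowded, and let $\zeta\le1/(4H)$. Then the set of $\x\in Q$ with $\min_{k\in S}\nt{\phi_k(\x)}\le\zeta$ has volume $\ll N\zeta|Q|$.
\end{lem}

\begin{proof}
Pick $\x_0\in Q$ with $|f(\x_0)|\le N$. Each $\phi_k$ varies by at most $1/(4H)$ on $Q$, so only indices with $\nt{\phi_k(\x_0)}\le1/(2H)$ contribute. The Fej\'er kernel $\Phi(u)=\sum_{|a|\le H}(1-|a|/H)\mathrm e(au)$ is nonnegative, and is at least $H/3$ when $\nt u\le1/(2H)$. Since
\[
\sum_{k\in S}\Phi(\phi_k(\x_0))=\#S+2\operatorname{Re}f(\x_0)\le3N,
\]
at most $9N/H$ indices contribute. Each gives one slab of width at most $2\zeta/T$, which meets $Q$ in volume $\ll H\zeta|Q|$.
\end{proof}

To show that crowded cubes are rare, assume for the rest of this section that
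\begin{equation}\label{sep}
\max(t_k/t_l,\,t_l/t_k)\ge1+1/N\quad\text{for distinct }k,l\in S.
\end{equation}
Put $\tau_1=N^{-10}$ and $\tau_2=N^{-10L}$. For $\tau\le\tau_1$, let $\cg(\tau)$ be the graph on $S$ in which $k\ne l$ are adjacent if $\|a\vv_k-b\vv_l\|\le\tau T$ for some coprime $1\le a,b\le H$. This inequality implies
\begin{equation}\label{ratio}
|\ln(at_k/bt_l)|\le\tau .
\end{equation}
For distinct positive integers $p,q\le X$ we have $|\ln(p/q)|\ge1/X$. Hence $(a,b)$ is determined by $(k,l)$, and we may set
\[
A_{kl}=\max(a,b),\qquad\xi_{kl}=a\vv_k-b\vv_l,\qquad\phi_{kl}=a\phi_k-b\phi_l .
\]

The relations \eqref{ratio} are only approximate. The point of the next lemma is that on a ball of the graph they come from exact relations between integers.

\begin{lem}\label{graph}
{\rm(i)} $\cg(\tau_1)$ has at most $N\sqrt{\Gamma HN}$ edges.

{\rm(ii)} The sum of $1/A_{kl}$ over the edges of $\cg(\tau_2)$ is at most $\Gamma N$.
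\end{lem}

\begin{proof}
Let $R\in\N$ and $\tau\le\min(\tau_1,N^{-5R})$. Suppose that $V\subset S$ lies within distance $R$ of a vertex $k_0$ of $\cg(\tau)$. We claim that
\begin{equation}\label{ball}
\sum_{\text{edges }kl\text{ inside }V}1/A_{kl}\le\tfrac12\Gamma\,\#V .
\end{equation}
For $k\in V$, multiply the fractions $a/b$ along a shortest path from $k_0$ to $k$. This gives a rational $q_k$, with numerator and denominator at most $N^R$, such that $|\ln(q_kt_{k_0}/t_k)|\le R\tau$. The $q_k$ are distinct by \eqref{sep}, because $2R\tau<1/(2N)$. For an edge $kl$ inside $V$, the rational $aq_k/(bq_l)$ has numerator and denominator at most $N^{2R+1}$, and its natural logarithm is at most $(2R+1)\tau<N^{-2R-1}$ in absolute value. So $aq_k=bq_l$. After clearing denominators, the $q_k$ are distinct positive integers with
\[
\gcd(q_k,q_l)/\sqrt{q_kq_l}=1/\sqrt{ab}\ge1/A_{kl}
\]
for every such edge. Thus \eqref{ball} follows from \eqref{BS}.

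(i) Let there be $DN$ edges, $D>0$. Repeatedly deleting vertices of degree less than $D$ leaves a nonempty subgraph with all degrees at least $D$. A ball of radius $2$ in this subgraph contains at least $D^2/2$ edges. Since $A_{kl}\le H$, \eqref{ball} gives $D^2\le\Gamma HN$.

(ii) We use the standard ball-growing argument. Let $V_R$ be the ball of radius $R$ about some vertex. As $\#S\le2^L$, there is $0\le R\le L$ with $\#V_{R+1}\le2\#V_R$. The edges touching $V_R$ lie inside $V_{R+1}$, so by \eqref{ball} they contribute at most $\Gamma\,\#V_R$. Delete $V_R$ and repeat in the remaining graph.
\end{proof}

\begin{lem}\label{mean}
If $Q$ is a cube of side $1/(\tau_1T)$ and $\x_0$ is any point of $Q$, then
\[
\frac1{|Q|}\int_Q|f|^2\ll NH+\sum_{\text{\rm edges }kl\text{ \rm of }\cg(\tau_1)}\min\Big(\frac H{A_{kl}},\frac1{\nt{\phi_{kl}(\x_0)}}\Big).
\]
\end{lem}

\begin{proof}
Let $\psi$ have Fourier transform $\hat\psi(\xi)=\prod_{i=1}^n\max(0,1-2n|\xi_i|)$. Then $\psi\ge0$, and $\psi\gg1$ on $[-1,1]^n$. So the left side is $\ll\int\psi(\mathbf u)|f(\x_0+\mathbf u/(\tau_1T))|^2\,d\mathbf u$, which equals
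\[
\sum_{k,l,a,b}\Big(1-\frac aH\Big)\Big(1-\frac bH\Big)\hat\psi\Big(\frac{a\vv_k-b\vv_l}{\tau_1T}\Big)\mathrm e\big(a\phi_k(\x_0)-b\phi_l(\x_0)\big).
\]
A nonzero term has $\|a\vv_k-b\vv_l\|\le\tau_1T$. If $k=l$ this forces $a=b$, and these terms total at most $NH$. If $k\ne l$, then $kl$ is an edge and $(a,b)$ is a multiple of its coprime pair. These terms total $\sum_{1\le d\le H/A_{kl}}w_d\,\mathrm e(d\phi_{kl}(\x_0))$, where $1\ge w_1\ge w_2\ge\dots\ge0$. Estimate this sum both trivially and by partial summation.
\end{proof}

\section{Proofs}\label{proofs}

\begin{proof}[Proof of Theorem \ref{win}]
(a)$\Rightarrow$(b). Let $\cz$ be $\delta$-uniformly discrete, and consider the potential game with parameters $\beta,s$. After Bob's first move, Alice fixes a small $c\le\delta/4$. She treats the index $k$ at the first turn $i$ with $\rho_it_k\le\delta/4$, by naming the set $\cl^{(cr_k/t_k)}$ which Lemma \ref{slab} gives for $B_i$ and $u=cr_k$.

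Finitely many indices are treated at turn $0$. Those treated at a turn $i\ge1$ satisfy $\beta\delta/4<\rho_it_k\le\delta/4$, so for them
\[
\sum_k(cr_k/t_k)^s\le\Big(\frac{4c\rho_i}{\beta\delta}\Big)^s\big(1+\log(1/\beta)\big)W_s .
\]
Hence all her moves are legal if $c$ is small. If $\rho_i\to0$ and the limit point $\x$ is in none of the named sets, then $d(M_k\x,Z_k)>cr_k$ for all $k$. Now apply Proposition \ref{potential}.

(b)$\Rightarrow$(c). This is the argument of \cite{BFKRW}. Let $\alpha=\alpha(K)$. By \cite[Lemma 3.2]{BFK}, for any hyperplane $\cl$, a ball of sufficiently small radius $\rho$ centered in $K$ contains a ball of radius $\alpha\rho$, centered in $K$ and disjoint from $\cl^{(\alpha\rho)}$. So once the balls in Schmidt's game are small, Alice can follow her strategy for the hyperplane absolute game with parameter $\min(\alpha\beta,1/4)$.

(c)$\Rightarrow$(d). Take $K=\R^n$.

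(d)$\Rightarrow$(a). Suppose that (a) fails. Since $r_k\le1$, we have $W_{2s}=\infty$ for some $s\le1/2$. Define a {\sl block\/} to be a set
\[
I=\{k:\ T\le t_k<2T,\ r\le r_k<2r\},
\]
where $T$ and $r\le1$ are integer powers of $2$. Blocks are finite and pairwise disjoint. If $r^s\#I$ were bounded, summing over $r$ would give $W_{2s}<\infty$. So $r^s\#I\to\infty$ along some sequence of distinct blocks. Split it into infinitely many infinite subsequences, one for each $p\in\N$.

Fix $p$, and choose $b\ge2p$ with $(4p+1)^n\le b^s$. Put $F=F_{p,b}$ and $F'=F_{2p,b}$, so that $F'\supset F\cup(F-F)$. Implied constants may now depend on $n,s,p,b$. The partial sums of length $j$ in the definition of $F'$ lie in $b^{-j}\Z^n$, and each has at most $b^{sl}$ continuations of length $j+l$. It follows that for $0<\rho\le\rho'$,
\begin{equation}\label{thin}
\begin{gathered}
\text{any subset of $F'$ of diameter $\ll\rho'$ is covered by}\\
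\text{$\ll(\rho'/\rho)^s$ balls of radius $\rho$ centered in that subset.}
\end{gathered}
\end{equation}

Let $R$ be a large constant, and let $k$ belong to a block $I$. Say that $g\in O(n)$ {\sl suits\/} $k$ if $\|M_kg\vv\|>1$ for all $\vv\in F'$ with $\|\vv\|\ge R/T$. For each $i\ge0$, use \eqref{thin} to cover $\{\vv\in F':2^iR\le T\|\vv\|<2^{i+1}R\}$ by $\ll(2^iR)^s$ balls of radius $1/T$. If $g$ does not suit $k$, then some center $\vv$ has $\|M_kg\vv\|\le3$. This implies $|\w\cdot g\vv|\le3/T$, where $\w$ is a fixed unit vector with $\|M_k\w\|=t_k$. For a given center in the $i$th shell, this event has Haar measure $\ll1/(2^iR)$. So $g$ fails to suit $k$ with probability $\ll\sum_i(2^iR)^{s-1}$. Fix $R$ so that this probability is at most $1/4$.

For each block, with probability at least $1/2$, $g$ suits at least half of its indices. Hence some $g$ does so for infinitely many blocks of the $p$th subsequence. Fix this $g$.

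Let $I$ be such a block, with $J=\lfloor2^{-n-1}\#I\rfloor$ large. Tile $\R^n$ by cubes of side $R/T$, and color them with $2^n$ colors so that distinct cubes of one color are at least $R/T$ apart. By \eqref{thin}, for each cube $Q$ meeting $F$ there are points $\x_{Q,1},\dots,\x_{Q,J}\in F\cap Q$, not necessarily distinct, such that every point of $F\cap Q$ is within $O(J^{-1/s}/T)$ of one of them. To each pair consisting of a color and a number $j\le J$, assign its own index $k\in I$ suited by $g$, and put
\[
Z_k=\{M_kg\x_{Q,j}:\ Q\text{ has this color and meets }F\}.
\]
Since $g$ suits $k$, distinct points of $Z_k$ are more than $1$ apart. For every $\x\in gF$ there is $k\in I$ with
\[
d(M_k\x,Z_k)/r_k\ll(r^s\#I)^{-1/s},
\]
and the right side tends to $0$ along our blocks.

Do this for every $p$, and put $Z_k=\{0\}$ for all unused indices. Then $\cz$ is uniformly discrete, and for every $p$ the set $\E$ misses some $gF_{p,b}$ with $b\ge2p$. By Lemma \ref{bob}, it is not $\alpha$-winning for any $\alpha$.
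\end{proof}

\begin{proof}[Proof of Theorem \ref{dim}]
(i) Let $\cz$ be $\delta$-uniformly discrete, with $\delta\le1$. We use the nested cubes of \cite[Theorem 2.1]{KRS} with ratio $1/4$, repeating each generation twice. They provide $Q_0\subset K$ with $\overline{Q_0}\subset U$, and partitions as in \S\ref{measures}, such that each cell $Q$ of level $i$ satisfies
\[
K\cap B(\x_Q,\lambda\rho_i)\subset Q\subset B(\x_Q,\rho_i),\qquad\rho_i=2^{-i}\rho_0 .
\]
Here $\x_Q\in K$, $\lambda>0$ is a constant, and $\rho_0$ is as small as we wish. Since $\mu$ is Federer, $\mu(B(\x_Q,\rho_i))\ll\mu(Q)$.

Let $c>0$ be small. Let $a_k$ be the least $i\ge0$ with $\rho_it_k\le\delta/4$, and $b_k$ the least $i\ge0$ with $\rho_it_k\le cr_k$. Both sequences are nondecreasing. We have $\rho_{a_k}t_k\ge\min(\delta/8,\rho_0t_1)$, so $a_k<b_k$ for small $c$.

Let $E_k$ be the union of the cells of level $b_k$ which contain a point with $d(M_k\x,Z_k)<cr_k$. Then $d(M_k\x,Z_k)\le3cr_k$ on $E_k$. By Lemma \ref{slab} and \eqref{decay}, $E_k$ satisfies \eqref{density} with $i^-=a_k$, $i^+=b_k$ and $\theta_k=C_1(cr_k)^\gamma$, where $C_1$ is independent of $k$ and $c$.

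If $a_k\le i\le b_k$, then $cr_k/2<\rho_it_k\le1$. So $r_k\le2^v\rho_it_k\le2$ for some integer $0\le v\le\log(4/c)$. Consequently, for every $i$,
\[
\sum_{k:\ a_k\le i\le b_k}\theta_k\le\omega:=C_1c^\gamma\log(8/c)\,\Sigma_\gamma .
\]
Put $\eta_i=\omega/i^2+8\sum_{b_k=i}\theta_k\le9\omega$. If $a_k<b_l\le b_k$, then by monotonicity $[a_l,b_l]$ contains $a_k$ (when $l\le k$) or $b_k$ (when $l>k$). Hence $\sum_{a_k<i\le b_k}\eta_i\le18\omega$. For small $c$ this is at most $1$, and \eqref{cost} holds.

Lemma \ref{local} gives a subset of $K\cap U$, of dimension at least $\underline d_\mu(U)-9\omega$, on which $d(M_k\x,Z_k)\ge cr_k$ for all $k$. Let $c\to0$.

(ii) Deleting finitely many indices does not affect the condition $\Sigma_1=\infty$. So there are disjoint finite sets $I_1,I_2,\dots$ such that Lemma \ref{cover} applies to $I_l$ with $\lambda=1/l$. Put $Z_k=M_kX_k$ for $k\in\bigcup I_l$, and $Z_k=\{0\}$ otherwise. Then $\cz$ is $1$-uniformly discrete, and $\inf_kd(M_kx,Z_k)/r_k=0$ for every $x$.
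\end{proof}

\begin{proof}[Proof of Theorem \ref{sqrt}]
Put $P=4(C_0+13)$. We shall choose $c_0>0$ small and then $L_0$ large, both in terms of $n$. Implied constants depend on $n$, but not on $c_0$ or $L_0$. Let $L\ge L_0$ be the least integer with $N=2^L\ge1/\vre$, and let $h=\lceil\sqrt L\,\rceil$. Put
\[
\kappa=2^{-Ph/4},\qquad H=\kappa^4N,\qquad\zeta=2^{-\nu}\in\Big(\frac{c_0}{2Nh},\frac{c_0}{Nh}\Big],\quad\nu\in\N .
\]
If $L_0$ is large, $H$ is a positive integer and $L\le\nu\le L+h$. It suffices to find a nonempty set of dimension at least $n-1/h$ on which $\nt{\phi_k}\ge\zeta$ for all $k$.

After rescaling $\x$, we may assume that $\|\vv_1\|\ge2^{10L^2}$. For $j\ge10L^2$ let $S_j=\{k:2^j\le\|\vv_k\|<2^{j+1}\}$. This set satisfies \eqref{sep} and has at most $N$ elements. So \S\ref{gcd} applies with $T=2^j$; denote the resulting objects by $f_j$ and $\cg_j(\tau)$.

We apply Lemma \ref{local} to Lebesgue measure and the dyadic subcubes of $[0,1)^n$, with $\eta_i=1/h$. Condition \eqref{cost} becomes
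\begin{equation}\label{cost2}
\sum_{E:\ i^+(E)=i}\theta(E)\,2^{(i^+(E)-i^-(E))/h}\le\frac1{4h}.
\end{equation}
Let $D_j$ be the union of the cubes of level $j+\nu$ which contain a point with $\min_{k\in S_j}\nt{\phi_k}<\zeta$. On $D_j$ this minimum is at most $3n\zeta\le1/(4H)$. For each $j$ there are three kinds of obstacles. Those of the first and third kinds together make up $D_j$.

\smallskip
{\sl First kind.} Take the part of $D_j$ outside the dyadic cubes which are crowded for $f_j$, with
\[
i^-=j+L-Ph+n+3,\qquad i^+=j+\nu .
\]
Cubes of level $i^-$ have side $2^{-n-3}/(HT)$. By Lemma \ref{fejer}, we may take $\theta\ll c_0/h$. Since $0<i^+-i^-\le(P+1)h$, the contribution to \eqref{cost2} is $\ll2^Pc_0/h$.

\smallskip
{\sl Second kind.} These obstacles control the relations which are not covered by Lemma \ref{graph}(ii). An edge $kl$ of $\cg_j(\tau_1)$ which is not in $\cg_j(\tau_2)$ satisfies $2^u<\|\xi_{kl}\|\le2^{u+1}$ for some integer $u$ with $j-10L^2\le u<j-10L$. Summing over the edges with a given $u$, put
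\[
\Psi_{j,u}(\x)=\sum_{kl}\min\big(N,\ 1/\nt{\phi_{kl}(\x)}\big).
\]
By Lemma \ref{graph}(i), there are at most $\Gamma\kappa^2N^2$ terms. Each term has mean $\ll L$ on every cube of level $u$: integrate first in a coordinate in which $\xi_{kl}$ has a component of size at least $2^u/\sqrt n$. On a cube of level $u+L$, the phase $\phi_{kl}$ varies by $O(1/N)$, so each term varies by a bounded factor.

Let $E_{j,u}$ be the union of the cubes of level $u+L$ on which $\Psi_{j,u}$ exceeds $\kappa N^2$ somewhere. Give it $i^-=u$ and $i^+=u+L$. We have $\Psi_{j,u}\gg\kappa N^2$ on $E_{j,u}$, so Markov's inequality allows $\theta\ll L\Gamma\kappa$. At most $10L^2$ pairs $(j,u)$ have a given $i^+$. Since $L/h\le h$, their total contribution to \eqref{cost2} is $\ll L^3\Gamma\kappa2^h$.

\smallskip
{\sl Third kind.} Take the part of $D_j$ inside the crowded dyadic cubes, with
\[
i^-=j-10L,\qquad i^+=j+\nu .
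\]
A cube $Q$ of level $i^-$ has side $1/(\tau_1T)$. Suppose that it contains a point $\x_0\in G_{i^+-1}$. All the $E_{j,u}$ are removed at levels below $j$, so $\Psi_{j,u}(\x_0)\le\kappa N^2$ for every $u$. Lemmas \ref{mean} and \ref{graph}(ii) give
\[
\frac1{|Q|}\int_Q|f_j|^2\ll NH+\Gamma NH+L^2\kappa N^2\ll L^2\Gamma\kappa N^2 .
\]
Since $|f_j|>N$ on crowded cubes, we may take $\theta\ll L^2\Gamma\kappa$. As $i^+-i^-\le12L$, the contribution to \eqref{cost2} is $\ll L^2\Gamma\kappa2^{12h}$.

\smallskip
By the choice of $P$, we have $\Gamma\kappa=2^{-13h}$. The left side of \eqref{cost2} is therefore $\ll2^Pc_0/h+h^62^{-h}$. So \eqref{cost2} holds if $c_0$ is small and $L_0$ is large. The set $G$ of Lemma \ref{local} is nonempty and has dimension at least $n-1/h$, and $\nt{\phi_k}\ge\zeta$ on $G$ for all $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{chrom}]
We use Katznelson's coloring \cite{Ka}. By Theorem \ref{sqrt}, there is $x$ with $\inf_k\nt{t_kx}\ge\zeta=c\vre/\sqrt{\log(1/\vre)}$. Divide $\T=\R/\Z$ into $\lceil1/\zeta\rceil$ equal half-open arcs, and color $a\in\Z$ by the arc containing $ax$. Adjacent integers receive different colors.
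\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Define $J\ge1$ by $2^{J+1}\le N<2^{J+2}$, and put $\sigma=2^{-J}/J\le12/(N\log N)$. We first construct a covering with shifts, and then absorb the shifts into the frequencies.

For $1\le j\le J$, the set of $u\in\T$ with $2^{J-j}u\in[\frac{j-1}J,\frac jJ]$ is a union of $2^{J-j}$ arcs of length $2^j\sigma$. Cut it into $2^J$ arcs of length $\sigma$, with midpoints $y_{j,i}$. For any $z\in\T$, the point $2^Jz$ lies in some $[\frac{j-1}J,\frac jJ]$. Therefore
\begin{equation}\label{shifted}
\min_{j,i}\nt{2^jz-y_{j,i}}\le\sigma/2\quad\text{for all }z\in\T.
\end{equation}

Let $q=(J2^J)!$ and $X=\{x\in\T:\nt{qx}\ge\sigma\}$. Every $x_0\in X$ has order greater than $1/\sigma$, possibly infinite. So for any $y$ there are infinitely many $u\in\N$ with $\nt{ux_0+y}<\sigma/2$. Hence there are distinct $u_{j,i}\in\N$ and a neighborhood $U$ of $x_0$ on which $\nt{u_{j,i}x+y_{j,i}}<\sigma/2$ for all $j,i$. Applying \eqref{shifted} to $z=Tx$, we get
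\[
\min_{j,i}\nt{(2^jT+u_{j,i})x}<\sigma\quad\text{for all }x\in U\text{ and all }T\in\N .
\]

The neighborhood $U$ does not depend on $T$. Cover the compact set $X$ by finitely many such neighborhoods, and assign to them large, rapidly increasing values of $T$. Let $(t_k)$ list $q$ and all the resulting numbers $2^jT+u_{j,i}$ in increasing order, and continue it by $t_{k+1}=4t_k$. Then $\inf_k\nt{t_kx}<\sigma$ for every $x$.

The terms fall into clusters of at most $2^J\le N/2$ elements. Each cluster lies in an interval $[Y,3Y/2)$, and $Y$ at least doubles from one cluster to the next. So $t_{k+N}$ lies at least two clusters after $t_k$, and $t_{k+N}>2t_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poly}]
We follow the proof of Theorem \ref{sqrt} with $n=1$, the same $P$, no rescaling, and $\eta_i=1/\sqrt i$. Choose nondecreasing powers of two $N_j\asymp2^{j/d}$ with $\#S_j\le N_j$. Put $h_j=\lceil\sqrt j\,\rceil$, and define $H_j$, $\zeta_j=2^{-\nu_j}$ and $D_j$ as before, with $N_j,h_j$ in place of $N,h$. We use only $j\ge j_0$, where $j_0$ is large in terms of $c_0$ and the sequence. The levels $i^+=j+\nu_j$ are then distinct and at most $3j$, so the right side of \eqref{cost} is at least $1/(4\sqrt{3j})$.

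The part of $D_j$ outside the crowded intervals has $i^-=j+\log H_j+4\ge j$, $i^+-i^-\le(P+1)h_j$ and $\theta\ll c_0/h_j$. Its contribution to \eqref{cost} is $\ll4^Pc_0/\sqrt j$.

For the rest of $D_j$ take $i^-=0$; no obstacles of the second kind are needed. By orthogonality and \eqref{BS},
\[
\int_0^1|f_j|^2\le H_j\sum_{k,l\in S_j}\frac{\gcd(t_k,t_l)}{\sqrt{t_kt_l}}\le2^{(2C_0-P)h_j}N_j^2 ,
\]
so we may take $\theta=2^{(2C_0-P)h_j}$. Since $\sum_{i\le3j}\eta_i\le4h_j$, the contribution to \eqref{cost} is at most $2^{-h_j}$.

Thus Lemma \ref{local} applies if $c_0$ is small and $j_0$ is large. As $\eta_i\to0$, it gives a set of dimension $1$ on which $\nt{t_kx-y_k}\ge\zeta_j$ for all $k\in S_j$, $j\ge j_0$. Finally, $\zeta_j\asymp c_0/(k\sqrt{\log k})$ for $k\in S_j$.
\end{proof}

\section{Concluding remarks}\label{remarks}

\subsection{The role of the targets}
Theorem \ref{sqrt} fails for general uniformly discrete targets. Let $\vre$ be small, and apply Lemma \ref{cover} with $\lambda=1$, $t_k=(1+\vre)^k$ and $r_k=r=C\vre/\log(1/\vre)$, where $C$ is a large absolute constant. This gives progressions $Z_k=t_kX_k$, with steps in $[2,4)$, such that $\inf_kd(t_kx,Z_k)\le r$ for every $x$.

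Likewise, the necessity statements in Theorems \ref{win} and \ref{dim} concern the class of all uniformly discrete targets. A particular $\cz$ can do better. In Theorem \ref{poly}, for instance, $\Sigma_1=\infty$.

\subsection{The remaining square root}
We have neither proved nor disproved that Theorem \ref{sqrt} holds with the bound $c\vre$. In our proof the square root comes from the following balance. Suppose that a proportion $\eta\asymp N\zeta$ is lost at each level. Over the $O(\log N)$ levels needed for orthogonality, the surviving set can shrink by a factor $N^{O(\eta)}$. The mean square estimate must beat this factor, which leads to $\log(N/H)\gg\eta\log N$. On the other hand, obstacles of the first kind need $\eta\log(N/H)\ll1$. Together these give $\eta\ll1/\sqrt{\log N}$. By Theorem \ref{sharp}, any further improvement must also use more than the number of terms in each dyadic range.

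\end{document}
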